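\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\title{Hadamard matrices with few factors of two: Golay arrays and roux}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a Hadamard matrix of order $2^tm$ exists whenever $t\geq\kappa^{\log^*m}$, where $\kappa$ is an absolute constant and $\log^*$ is the iterated logarithm.
Earlier theorems of this kind require $t$ to grow like $\log m$.
We prove a similar result for matrices of $p$th roots of unity, for every prime $p$, and deduce the existence of roux, antipodal covers of complete graphs, and equiangular tight frames in the corresponding sizes.
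\end{abstract}

\section{Introduction}
\label{sec.intro}

Fix a prime $p$, and let $C_p$ denote the group of complex $p$th roots of unity.
An $h\times h$ matrix $H$ with entries in $C_p$ is a \textbf{Butson matrix} of order $h$ if $HH^*=hI$.
When $p=2$, it is a \textbf{Hadamard matrix}.
We ask which orders occur.
The Hadamard conjecture predicts that every multiple of $4$ is the order of a Hadamard matrix, and many existence questions for optimal line packings lead back to it.

A case in point is the theory of \textit{roux}, which Iverson and Mixon~\cite{IversonM} introduced as a combinatorial generalization of doubly transitive lines.
They name new constructions as the next task for that theory.
In their Example~5.11, they propose a family of roux that would give $d^2$ equiangular lines in $\mathbb{C}^d$.
Each member requires a companion real packing of $d^2$ lines, and for its existence they appeal to the Hadamard conjecture.
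Likewise, the parameters with $\delta=-2$ in their Table~1 are those that Butson matrices produce for odd $p$.
In this paper, we show that the orders of Butson matrices, and hence the sizes of these roux, are far more plentiful than was known.

We set notation in Subsection~\ref{subsec.prelim}, and we state our results after an example in Subsection~\ref{subsec.main}.
Subsection~\ref{subsec.context} compares them with earlier work, and Subsection~\ref{subsec.outline} describes the other sections.

\subsection{Preliminaries}
\label{subsec.prelim}

\subsubsection{Matrices and iterated logarithms}

A \textbf{monomial matrix} is a square matrix with exactly one nonzero entry in each row and each column, all of these entries lying in $C_p$.
Monomial matrices of a given size form a group, and the product of a monomial matrix with a Butson matrix is a Butson matrix.
Both classes are closed under tensor products.

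We work with square matrices over $\mathbb{C}[z,z^{-1}]$.
For $P=\sum_sP[s]z^s$, put $P^*:=\sum_sP[s]^*z^{-s}$.
Then $(PQ)^*=Q^*P^*$, and if $PP^*=cI$ for a constant $c\neq0$, then also $P^*P=cI$.

For $x\geq1$, the \textbf{iterated logarithm} $\log^*x$ is the number of times $\log_2$ must be applied to $x$ to reach a value of at most $1$.
We write $\log^{(k)}$ for the $k$-fold composition of $\log_2$, while $\log$ denotes the natural logarithm.
Implied constants may depend on $p$.

\subsubsection{Roux and equiangular tight frames}

Unit vectors form an \textbf{equiangular tight frame (ETF)} for their span if their Gram matrix is a multiple of an orthogonal projection and has the form $I+\mu\mathcal{S}$, where $\mu>0$ and $\mathcal{S}$ has zero diagonal and unimodular entries elsewhere.
We call $\mathcal{S}$ the \textbf{signature matrix}.

Let $\Gamma$ be a finite abelian group.
Consider an $n\times n$ matrix $B$ over the group ring $\mathbb{C}[\Gamma]$ with zero diagonal, such that $B_{ji}=B_{ij}^{-1}\in\Gamma$ for $i\neq j$.
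By Lemma~2.3 in~\cite{IversonM}, $B$ is a \textbf{roux} precisely when
\[
B^2=(n-1)I+\sum_{\gamma\in\Gamma}c_\gamma\gamma B
\]
for some numbers $c_\gamma$, its \textbf{parameters}.
Applying a character of $\Gamma$ to the entries of a roux gives the signature matrix of an ETF~\cite[Theorem~3.1]{IversonM}.
Applying the regular representation instead gives the adjacency matrix of the \textbf{roux graph}.
If $c_\gamma=c>0$ for every $\gamma\neq1$, then this graph is a regular abelian distance-regular antipodal cover of the complete graph with parameters $(n,|\Gamma|,c)$, or an $(n,|\Gamma|,c)$-\textsc{drackn} for short~\cite[Theorem~4.2(d)]{IversonM}.

\subsection{Motivating example and main results}
\label{subsec.main}

Take $p=2$.
No two polynomials $f,g$ with three consecutive coefficients in $\{\pm1\}$ satisfy $ff^*+gg^*=6$.
This changes if the coefficients may be monomial matrices.
Put
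\[
T=\begin{bmatrix}0&-1\\1&0\end{bmatrix},
\qquad
P(z)=\begin{bmatrix}
I+Iz-Iz^2&I+Tz+Iz^2\\
-I+Tz-Iz^2&-I+Iz+Iz^2
\end{bmatrix}.
\]
A short calculation gives $PP^*=6I$.
Substitute the $3\times3$ cyclic shift for $z$, and multiply each monomial coefficient by a Hadamard matrix of order $2$.
The result is a Hadamard matrix of order $12$.
Now consider
\[
P(z)\begin{bmatrix}I&0\\0&z^3I\end{bmatrix}P(z^6).
\]
Each of its four blocks has $18$ consecutive coefficients, and each coefficient is again a $2\times2$ monomial matrix.
The length has grown, but the coefficients have not.
Moreover, this step does not need the coefficients to commute.
The following definition records what it does need.

\begin{definition}
A \textbf{Golay array} of \textbf{length} $\ell$, \textbf{width} $D$ and \textbf{degree} $r$ is a $D\times D$ block matrix $P=[P_{uv}]$ over $\mathbb{C}[z,z^{-1}]$ such that
\begin{itemize}
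\item[(G1)]
$P_{uv}=\sum_{s=0}^{\ell-1}P_{uv}[s]z^s$, where every $P_{uv}[s]$ is an $r\times r$ monomial matrix, and
\item[(G2)]
$PP^*=D\ell I$.
\end{itemize}
\end{definition}

We will see that lengths can be multiplied (along with a factor of $D$) at no cost in width or degree, and that they can be added at a controlled cost.
The task is then to express a given integer through products and sums, with as few nested sums as possible.
This leads to our main result.

\begin{theorem}
\label{thm.hadamard}
There is an absolute constant $\kappa$ such that a Hadamard matrix of order $2^tm$ exists for all positive integers $m$ and $t$ with $t\geq\kappa^{\log^*m}$.
\end{theorem}

The proof works for every prime.

\begin{theorem}
\label{thm.butson}
For each prime $p$, there is an integer $\kappa_p$ such that a Butson matrix over $C_p$ of order $(2p^2)^tm$ exists for all positive integers $m$ and $t$ with $t\geq\kappa_p^{\log^*m}$.
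\end{theorem}

Some factor of $2$ is necessary here.
For example, if $p=3$ and $h=3^b\cdot5$, then $|\det H|^2=h^h$ is impossible, since $5$ is inert in $\mathbb{Z}[e^{2\pi\mathrm{i}/3}]$ and divides $h^h$ to an odd power.

\begin{corollary}
\label{cor.orders}
For each prime $p$, there is an integer-valued function $g$, with $g(n)=o(\log^{(k)}n)$ for every fixed $k$, such that the following hold whenever $h\leq n$ is a positive multiple of $g(n)$.
\begin{itemize}
\item[(a)]
There is a Butson matrix of order $h$.
\item[(b)]
There is an $h^2\times h^2$ roux for $C_p$ whose graph is an $(h^2,p,h^2/p)$-\textsc{drackn}.
Each nontrivial character sends it to the signature matrix of an ETF of $h^2$ vectors in dimension $h(h+1)/2$.
\end{itemize}
\end{corollary}

In particular, the gaps between orders of Hadamard matrices grow more slowly than any fixed iterate of the logarithm.
We do not prove the Hadamard conjecture, which amounts to $t=2$ in Theorem~\ref{thm.hadamard}, nor do we obtain a bounded exponent.
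Our constants are large, and the results are asymptotic in nature.

\subsection{Context}
\label{subsec.context}

Seberry~\cite{Seberry} proved in 1976 that every $m$ admits a Hadamard matrix of order $2^tm$, with $t$ about $2\log_2m$.
Craigen~\cite{Craigen} lowered the coefficient of $\log_2m$ to $2/3$.
It was lowered further to $3/8$ by Craigen, Holzmann and Kharaghani~\cite{CraigenHK}, to $1/5$ by Livinskyi~\cite{Livinskyi}, and to $3/20$ by Du and Jiang~\cite{DuJ}.
De Launey~\cite{deLauney} obtained any positive coefficient, but only for a set of $m$ of positive density.
To our knowledge, no bound of the form $t=o(\log m)$ has been published for all $m$.
As for counting, de Launey and Gordon~\cite{deLauneyG} showed that the number of Hadamard orders up to $n$ is at least $(n/\log n)\exp(c(\log\log\log n)^2)$ for some $c>0$.
Corollary~\ref{cor.orders} gives at least $n/\log^{(k)}n$ for every fixed $k$ and all large $n$.

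Less is known for odd $p$.
Butson~\cite{Butson} constructed the orders $2^ap^b$ with $a\leq b$.
De Launey and Dawson~\cite{deLauneyD} constructed order $kp$ when $k$ is a Hadamard order and $p$ is exponentially large in $k$.
We know of no earlier analogue of Seberry's theorem for a fixed odd prime.

Several ingredients of our proof have precursors.
The idea of combining complementary sequences over a group of signed permutations, and converting to a Hadamard matrix at the end, is Craigen's~\cite{Craigen}.
Our multiplication is a noncommutative form of the constructions of Golay~\cite{Golay} and Turyn~\cite{Turyn}, written as a cascade of paraunitary matrices as in signal processing~\cite{BudisinS}.
Golay arrays of degree $1$ are complete complementary codes~\cite{SuehiroH}.
Lemma~\ref{lem.four} is essentially Butson's matrix of order $2p$.
The factorization in Lemma~\ref{lem.residues} uses blocks of digits of doubling length, a device familiar from multiple-precision arithmetic~\cite{Brent}.
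What is new is that sums and products are performed within one class of noncommutative objects, so that they can be nested, together with the arithmetic that exploits this.
The one deep input is a theorem of Drappeau and Shao~\cite{DrappeauS} on sums of smooth numbers, which builds on work of Harper~\cite{Harper}.

\subsection{Outline}
\label{subsec.outline}

Section~\ref{sec.arrays} establishes the rules for adding and multiplying lengths of Golay arrays.
Section~\ref{sec.lengths} shows that these rules reach every integer $m$ with $O(\log^*m)$ nested sums.
Section~\ref{sec.apps} treats roux, maximal determinants, and the limits of the method.
The results of Subsection~\ref{subsec.main} are proved in Section~\ref{sec.summary}.

\section{Golay arrays}
\label{sec.arrays}

From now on, put $w:=2p^2$.
For $j\geq1$, let $L_j$ denote the set of lengths of Golay arrays of width $w^j$ and degree $w^{3^j}$.

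\begin{theorem}
\label{thm.rules}
The following hold for every $j\geq1$.
\begin{itemize}
\item[(L1)]
$1\in L_j$ and $L_j\subseteq L_{j+1}$.
\item[(L2)]
If $a,b\in L_j$, then $w^jab\in L_j$.
\item[(L3)]
If $a,b\in L_j$, then $a+b\in L_{j+1}$.
\end{itemize}
\end{theorem}

The proof comes at the end of this section.
Addition requires certain cross terms to cancel.
When $p$ is odd, we have $-1\notin C_p$, and the following matrices supply the missing sign.

\begin{lemma}
\label{lem.four}
There are Butson matrices $A_{00},A_{01},A_{10},A_{11}$ of order $p$ such that
\begin{equation}
\label{eq.four}
A_{00}A_{10}^*+A_{01}A_{11}^*=0.
\end{equation}
Consequently, every power of $w$ is the order of a Butson matrix.
\end{lemma}

\begin{proof}
If $p=2$, let $A_{00}=A_{01}=A_{10}=-A_{11}$ be a Hadamard matrix of order $2$.
If $p$ is odd, put $\zeta=e^{2\pi\mathrm{i}/p}$, let $\alpha_0=1$, and let $\alpha_1$ be a nonsquare in $\mathbb{F}_p$.
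For $l\in\{0,1\}$ and $x,y\in\mathbb{F}_p$, define
\[
(A_{0l})_{xy}=\zeta^{\alpha_lx^2+xy},
\qquad
(A_{1l})_{xy}=\zeta^{-(x-y)^2/(4\alpha_l)}.
\]
Each is obtained from the Fourier matrix by permuting and scaling rows and columns, so each is a Butson matrix.
The substitution $y=x'-2\alpha_lx+2\alpha_lv$ gives
\[
(A_{0l}A_{1l}^*)_{xx'}
=\sum_y\zeta^{\alpha_lx^2+xy+(x'-y)^2/(4\alpha_l)}
=\zeta^{xx'}\sum_v\zeta^{\alpha_lv^2}.
\]
As $l$ and $v$ vary, $\alpha_lv^2$ takes each value in $\mathbb{F}_p$ twice.
This proves~\eqref{eq.four}.
In both cases, the block matrix $[A_{kl}]$ is a Butson matrix of order $2p$.
Its tensor product with $A_{00}$ has order $w$, and we may take tensor powers.
\end{proof}

\begin{lemma}[Butson matrices from Golay arrays]
\label{lem.flatten}
If $\ell\in L_j$, then there is a Butson matrix of order $w^{j+3^j}\ell$.
\end{lemma}

\begin{proof}
Let $P$ have length $\ell$, width $D=w^j$ and degree $r=w^{3^j}$, and let $F$ be a Butson matrix of order $r$.
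Define $H$ by $r\times r$ blocks, indexed by $\{0,\ldots,D-1\}\times\mathbb{Z}_\ell$, as follows:
\[
H_{(u,a),(v,b)}=P_{uv}[(b-a)\bmod\ell]\cdot F.
\]
By (G1), all entries of $H$ lie in $C_p$.
The $((u,a),(u',a'))$ block of $HH^*$ is $r$ times the sum of the coefficients of $z^s$ in $(PP^*)_{uu'}$ over all $s\equiv a'-a\bmod\ell$.
Hence (G2) gives $HH^*=rD\ell I$.
\end{proof}

\begin{lemma}[Basic transformations]
\label{lem.basic}
Let $P$ and $Q$ be Golay arrays of width $D$ and degree $r$, with lengths $a$ and $b$, respectively.
\begin{itemize}
\item[(a)]
For every positive integer $k$, there is a Golay array of length $a$, width $D$ and degree $kr$.
\item[(b)]
There is a Golay array of length $a$, width $wD$ and degree $r$.
\item[(c)]
There are Golay arrays $X$ and $Y$ of width $D$ and degree $Dr^2$, with lengths $a$ and $b$, such that $XY=YX$.
\end{itemize}
\end{lemma}

\begin{proof}
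For (a), use the blocks $P_{uv}\otimes I_k$.
For (b), use the blocks $A_{u'v'}P_{uv}$, where $A$ is a Butson matrix of order $w$.

For (c), put $X=P\otimes I_{Dr}$ and $Y=I_{Dr}\otimes Q$.
These commute, and they satisfy $XX^*=DaI$ and $YY^*=DbI$.
It remains to find one partition of the indices for which both satisfy (G1).
Write an index as $(u,\alpha,v,\beta)$, where $u,v\in\mathbb{Z}_D$ number the blocks of $P$ and $Q$, and $\alpha,\beta$ are positions within those blocks.
Sort the indices into $D$ classes according to $u+v\in\mathbb{Z}_D$.
Each class has $Dr^2$ members.
In row $(u,\alpha,v,\beta)$ of a coefficient $X[s]=P[s]\otimes I$, the nonzero entries lie in $C_p$ and occur in columns $(u',\alpha',v,\beta)$, with exactly one for each $u'\in\mathbb{Z}_D$.
So this row has exactly one nonzero entry in each class of columns.
Likewise, each column has exactly one nonzero entry in each class of rows.
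Thus every block of $X[s]$ is monomial.
The same argument applies to $Y$, with the roles of $u$ and $v$ exchanged.
\end{proof}

\begin{lemma}[Multiplying lengths]
\label{lem.product}
Given Golay arrays of width $D$ and degree $r$ with lengths $a$ and $b$, there is a Golay array of length $Dab$, width $D$ and degree $r$.
\end{lemma}

\begin{proof}
Call the given arrays $P$ and $Q$, and put
\[
R:=P(z)\cdot\operatorname{diag}(I_r,z^aI_r,\ldots,z^{(D-1)a}I_r)\cdot Q(z^{Da}).
\]
Then $RR^*=Da\cdot Db\cdot I$, which is (G2) for length $Dab$.
Furthermore,
\[
R_{uv}=\sum_{s=0}^{a-1}\sum_{k=0}^{D-1}\sum_{s'=0}^{b-1}P_{uk}[s]\,Q_{kv}[s']\,z^{s+ak+Das'}.
\]
Each exponent in $\{0,\ldots,Dab-1\}$ appears once, and its coefficient is a product of two monomial matrices.
This gives (G1).
\end{proof}

\begin{lemma}[Adding lengths]
\label{lem.sum}
Given Golay arrays of width $D$ and degree $r$ with lengths $a$ and $b$, there is a Golay array of length $a+b$, width $wD$ and degree $Dr^2$.
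\end{lemma}

\begin{proof}
Take $X$ and $Y$ from Lemma~\ref{lem.basic}(c), and define
\[
\begin{bmatrix}R_{00}&R_{01}\\R_{10}&R_{11}\end{bmatrix}
:=
\begin{bmatrix}
X\otimes A_{00}&z^aY\otimes A_{01}\\
z^{b-1}Y^*\otimes A_{10}&z^{a+b-1}X^*\otimes A_{11}
\end{bmatrix}.
\]
Since $XY=YX$, equation~\eqref{eq.four} gives
\[
R_{00}R_{10}^*+R_{01}R_{11}^*
=z^{1-b}XY\otimes(A_{00}A_{10}^*+A_{01}A_{11}^*)=0.
\]
Also, $R_{k0}R_{k0}^*+R_{k1}R_{k1}^*=pD(a+b)I$ for $k\in\{0,1\}$.
Now let $U$ be the $2\times2$ block matrix with blocks
\[
U_{km}:=R_{k0}\otimes A_{0m}+R_{k1}\otimes A_{1m},
\qquad
(k,m\in\{0,1\}).
\]
We have $\sum_mA_{lm}A_{l'm}^*=2pI$ if $l=l'$, and this sum vanishes otherwise.
Therefore
\[
\sum_mU_{km}U_{k'm}^*=2p\sum_lR_{kl}R_{k'l}^*\otimes I_p,
\]
and so $UU^*=2p^2D(a+b)I$.
This is (G2) for width $wD$.

For (G1), observe that the exponents in $R_{00}$ and $R_{01}$ fill the intervals $[0,a)$ and $[a,a+b)$, while those in $R_{10}$ and $R_{11}$ fill $[0,b)$ and $[b,a+b)$.
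So for each $s\in[0,a+b)$, exactly one of the two terms of $U_{km}$ contributes to the coefficient of $z^s$.
That coefficient has the form $Z\otimes A\otimes A'$, where $Z$ is a $D\times D$ array of monomial matrices of size $Dr^2$, and $A,A'$ are $p\times p$ with entries in $C_p$.
After a reordering of indices that does not depend on $s$, it is a $p^2D\times p^2D$ array of monomial matrices of size $Dr^2$.
Hence $U$ has width $2p^2D$ and degree $Dr^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.rules}]
The $1\times1$ matrix $[1]$ is a Golay array of length, width and degree $1$.
So (L1) follows from Lemma~\ref{lem.basic}(a) and (b).
Next, (L2) is Lemma~\ref{lem.product}.
For (L3), Lemma~\ref{lem.sum} gives width $w^{j+1}$ and degree $w^{j+2\cdot3^j}$.
This degree divides $w^{3^{j+1}}$, so Lemma~\ref{lem.basic}(a) applies.
\end{proof}

\section{Golay lengths}
\label{sec.lengths}

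This section uses only the rules (L1)--(L3).
For $x\geq1$, define the \textbf{depth} $\Delta(x)$ to be the least $j$ such that $L_j$ contains every positive integer up to $x$.
By (L1) and (L3), $\Delta(x)$ is finite.

\begin{theorem}
\label{thm.depth}
There is an integer $c$, depending only on $p$, such that $\Delta(x)\leq c\log^*x$ for all $x>1$.
\end{theorem}

The plan is to write a given integer as a sum of boundedly many products of much smaller numbers.
The following result suggests that this is possible.

\begin{proposition}[Drappeau and Shao~\cite{DrappeauS}]
\label{prop.smooth}
There are absolute constants $q$, $\beta$ and $N_0$ such that every integer $N\geq N_0$ is a sum of at most $q$ positive integers, none of which has a prime factor exceeding $(\log N)^\beta$.
\end{proposition}

(Drappeau and Shao prove more: the summands may be taken to be $k$th powers for any fixed $k\geq2$, with constants depending on $k$.)
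We take $q$ to be a positive integer.
The obstacle to applying Proposition~\ref{prop.smooth} directly is that each use of (L2) introduces a power of $w$.
Thus the proposition only helps with integers whose expansion in base $w$ ends in many zeros.
We will obtain the final digits from a second layer of products.
First, we collect some consequences of the rules.

\begin{lemma}\
\label{lem.easy}
\begin{itemize}
\item[(a)]
If $f\geq0$, $a_1,\ldots,a_f\in L_j$, and $e\geq jf$ is an integer, then $w^ea_1\cdots a_f\in L_j$.
\item[(b)]
Every nonempty sum of at most $2^i$ members of $L_j$ lies in $L_{j+i}$.
\item[(c)]
$\Delta(x)=O(\log\log x)$ as $x\to\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
Repeated use of (L2) with $j=1$ and $b=1$ shows that every power of $w$ lies in $L_1$.
For (a), start with $w^{e-jf}\in L_j$ and apply (L2) once for each $a_i$.
For (b), add in pairs using (L3) and (L1).
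For (c), note that each positive integer up to $x$ is a sum of at most $w(1+\log_wx)$ powers of $w$, and apply (b).
\end{proof}

Given a large real number $x$, we put
\[
y:=\exp\big((\log\log x)^2\big),
\qquad
j:=\Delta(y).
\]
By Lemma~\ref{lem.easy}(c), we have $j=O(\log\log\log x)$.
We may therefore assume that $x$ is large enough that $\log x\geq2$ and
\begin{equation}
\label{eq.large}
y\geq\max\{N_0,(\log x)^\beta\},
\qquad
(j+q+1)\log_2\log x+1\leq\tfrac18\log_wy.
\end{equation}
In particular, $\log_wy\geq8j$.

\begin{lemma}[Lengths with trailing zeros]
\label{lem.padded}
Let $N$ and $e$ be positive integers with $N\leq x$ and $N\leq w^e$.
Then $w^eN\in L_{j+q}$.
\end{lemma}

\begin{proof}
If $e\leq\frac12\log_wy$, then $w^eN\leq y$, and so $w^eN\in L_j$.
Assume instead that $e>\frac12\log_wy$, so that $e>2j$.
By Proposition~\ref{prop.smooth} and~\eqref{eq.large}, $N$ is a sum of at most $q$ positive integers with no prime factor exceeding $y$.
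(If $N<N_0$, then $N$ itself is such an integer.)

Write one of these summands as a product of $f\geq1$ positive integers that are each at most $y$, with $f$ as small as possible.
The product of any two of the factors exceeds $y$, and so $y^{\lfloor f/2\rfloor}\leq N\leq w^e$.
It follows that
\[
jf\leq j+\frac{2je}{\log_wy}\leq\frac e2+\frac e4\leq e.
\]
All of the factors lie in $L_j$, so Lemma~\ref{lem.easy}(a) shows that $w^e$ times this summand lies in $L_j$.
Summing with Lemma~\ref{lem.easy}(b) gives $w^eN\in L_{j+q}$.
\end{proof}

\begin{lemma}[Lengths with prescribed residues]
\label{lem.residues}
Let $J\geq1$ be an integer, put $k=2^J$ and $e=(j+q+1)J$, and suppose $w^k\leq x$.
For every integer $v\equiv1\bmod w$, there is a positive integer $u$ such that
\[
u\equiv v\bmod w^k,
\qquad
u<w^{2k},
\qquad
w^eu\in L_{j+q+1}.
\]
\end{lemma}

\begin{proof}
We construct $u_0,\ldots,u_{J-1}$ so that $u_0\cdots u_{i-1}\equiv v\bmod w^{2^i}$ for $0\leq i\leq J$.
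For $i=0$, this is our hypothesis on $v$.
Suppose it holds for some $i<J$.
Then $u_0\cdots u_{i-1}$ is prime to $w$, and we let $u_i$ be the least positive residue of $v(u_0\cdots u_{i-1})^{-1}$ modulo $w^{2^{i+1}}$.
This gives the congruence for $i+1$.
Since $u_i\equiv1\bmod w^{2^i}$, we have
\[
u_i=1+w^{2^i}d_i,
\qquad
0\leq d_i<w^{2^i}.
\]
If $d_i\neq0$, then $w^{2^i}d_i\in L_{j+q}$ by Lemma~\ref{lem.padded}.
Hence $u_i\in L_{j+q+1}$ in all cases.

Put $u=u_0\cdots u_{J-1}$.
Then $u\equiv v\bmod w^k$ and $u<w^{2+4+\cdots+2^J}<w^{2k}$.
Finally, $u$ is a product of $J$ members of $L_{j+q+1}$, so Lemma~\ref{lem.easy}(a) gives $w^eu\in L_{j+q+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.depth}]
We claim that for all large $x$,
\begin{equation}
\label{eq.recursion}
\Delta(x)\leq\Delta(y)+q+5.
\end{equation}
Let $\ell$ be an integer with $y<\ell\leq x$.
Since $\log_w\ell>8$, there is $k=2^J$ with $J\geq1$ such that
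\[
w^{4k}\leq\ell<w^{8k}.
\]
Put $e=(j+q+1)J$.
We have $k\leq\log x$, and so~\eqref{eq.large} gives
\[
e+1\leq\tfrac18\log_wy<k.
\]
Choose $b\in\{1,\ldots,w^{e+1}\}$ with $\ell-b\equiv w^e\bmod w^{e+1}$.
Then $b\leq y$, and so $b\in L_j$.
Write $\ell-b=w^ev$, where $v\equiv1\bmod w$, and take $u$ from Lemma~\ref{lem.residues}.

The integer $\ell-b-w^eu=w^e(v-u)$ is divisible by $w^k$ and less than $w^{8k}$.
It is positive since $b+w^eu<w^k+w^{3k}<w^{4k}$.
Expanding it in base $w^k$ gives
\[
\ell=b+w^eu+\sum_{i=1}^7w^{ik}N_i,
\qquad
0\leq N_i<w^k.
\]
By Lemma~\ref{lem.padded}, each nonzero $w^{ik}N_i$ lies in $L_{j+q}$.
Thus $\ell$ is a sum of at most nine members of $L_{j+q+1}$, and Lemma~\ref{lem.easy}(b) gives $\ell\in L_{j+q+5}$.
This proves~\eqref{eq.recursion}.

Applying the map $x\mapsto y$ twice produces $\exp((2\log\log\log x)^2)$, which is at most $\log_2x$ for large $x$.
Since $\Delta$ is nondecreasing, there is $x_0\geq2$ such that
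\[
\Delta(x)\leq\Delta(\log_2x)+2(q+5),
\qquad
(x>x_0).
\]
The theorem follows by induction on $\log^*x$, with $c=\max\{\Delta(x_0),2(q+5)\}$.
\end{proof}

\section{Applications and examples}
\label{sec.apps}

\subsection{Consequences for roux and equiangular tight frames}

The following construction is known; see Goethals and Seidel~\cite{GoethalsS} for $p=2$, and Klin and Pech~\cite{KlinP} for covers of complete graphs.
We include the short proof.

\begin{lemma}[Roux from Butson matrices]
\label{lem.roux}
Given a Butson matrix of order $h\geq2$, put $n=h^2$.
Then there is an $n\times n$ roux $B$ for $C_p$ with parameters $c_1=n/p-2$ and $c_\gamma=n/p$ for $\gamma\neq1$.
Each nontrivial character sends $B$ to the signature matrix of an ETF in dimension $h(h+1)/2$.
\end{lemma}

\begin{proof}
Let $H$ be the Butson matrix, and define $K_{(i,a),(j,b)}:=H_{ib}\overline{H_{ja}}$.
Then $K$ is self-adjoint, has ones on the diagonal, and satisfies $K^2=nI$.
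Let $B$ be the matrix over $\mathbb{C}[C_p]$ with zero diagonal whose other entries are those of $K$, regarded as group elements.
For $u\neq v$, the $n$ numbers $K_{ux}K_{xv}\overline{K_{uv}}$ lie in $C_p$ and sum to zero.
Since $p$ is prime, each member of $C_p$ occurs $n/p$ times among them.
The terms with $x\in\{u,v\}$ equal $1$, and removing them gives $B^2=(n-1)I+\sum_\gamma c_\gamma\gamma B$ with the stated parameters.

A nontrivial character sends $B$ to a signature matrix $\mathcal{S}$ with $\mathcal{S}^2=(n-1)I-2\mathcal{S}$.
Its eigenvalues are $h-1$ and $-h-1$.
Since $\mathcal{S}$ has trace zero, the former has multiplicity $h(h+1)/2$.
This is the rank of the Gram matrix $I+\mathcal{S}/(h+1)$.
\end{proof}

For $p=2$, the ETFs in Lemma~\ref{lem.roux} are real.
In particular, the real packing required in Example~5.11 of~\cite{IversonM}, which has $d^2$ vectors in dimension $\binom{d+1}2$ for $d=4j(j+1)$, exists whenever $j\leq x$ is a multiple of $g(8x^2)$.
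Here, $g$ is the function in Corollary~\ref{cor.orders}.

\subsection{Consequences for maximal determinants}

Let $M(n)$ denote the largest determinant of an $n\times n$ matrix with entries in $\{\pm1\}$.
Hadamard's inequality states that $M(n)\leq n^{n/2}$.
It turns out that this is nearly sharp for every large $n$.

\begin{corollary}
For every fixed $k$ and all large $n$, we have $M(n)\geq n^{n/2}/\log^{(k)}n$.
\end{corollary}

\begin{proof}
Let $h$ be the largest Hadamard order not exceeding $n$, and put $d=n-h$.
Brent, Osborn and Smith~\cite{BrentOS} show that
\[
M(n)\geq\Big(\frac{\pi e}2\Big)^{-d/2}\Big(1-d^2\sqrt{\frac{\pi}{2h}}\Big)\,n^{n/2}.
\]
By Corollary~\ref{cor.orders}(a), we have $d<g(n)=o(\log^{(k+1)}n)$, and the result follows.
\end{proof}

\subsection{Lengths of bounded depth}

\begin{example}
Given any positive integer $b$, choose $j$ with $b\in L_j$.
Then $(w^jb)^k\in L_j$ for every $k\geq1$ by (L2), and so $(w^jb)^k+1\in L_{j+1}$.
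By Lemma~\ref{lem.flatten}, there are Butson matrices of order $w^t((w^jb)^k+1)$ with $t$ independent of $k$.
\end{example}

Such examples cannot cover all integers.
Let $L_j'\subseteq L_j$ be the smallest sets that obey (L1)--(L3).
Then $L_1'$ consists of the powers of $w$, and $L_{j+1}'$ lies in the multiplicative semigroup generated by $L_j'$ and $L_j'+L_j'$.
Consider the property of a set $A$ that $\sum_{a\in A}a^{-\sigma}<\infty$ for all $\sigma>0$.
It passes from $A$ to $A+A$ because $a+b\geq\sqrt{ab}$, and it passes to the semigroup generated by $A$ by comparison with an Euler product.
So each $L_j'$ has this property, and hence has $x^{o(1)}$ members up to $x$.
A bounded exponent in Theorem~\ref{thm.hadamard} would therefore require a further construction.

\section{Summary and remaining proofs}
\label{sec.summary}

Golay arrays reduce the construction of Butson matrices to a problem about nested sums and products of integers, and every integer $m$ is reached at depth $O(\log^*m)$.
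Two problems stand out.
The first is to bound the exponent $t$ by a constant, which would show that Hadamard orders have positive density.
The second is to prove an analogue of Theorem~\ref{thm.hadamard} for antisymmetric conference matrices.
By Lemma~2.4 in~\cite{IversonM}, that would give roux for $C_4$ of size $2^tm$.

It remains to prove the results of Subsection~\ref{subsec.main}.

\begin{proof}[Proof of Theorem~\ref{thm.butson}]
The case $m=1$ is in Lemma~\ref{lem.four}.
For $m\geq2$, put $j=\Delta(m)$.
By Lemma~\ref{lem.flatten}, there is a Butson matrix of order $w^{j+3^j}m$.
Theorem~\ref{thm.depth} gives
\[
j+3^j\leq4^j\leq(4^c)^{\log^*m}.
\]
Take $\kappa_p=4^c$.
Larger exponents are obtained by tensoring with Butson matrices of order $w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.hadamard}]
Apply Theorem~\ref{thm.butson} with $p=2$, so that $w=8$.
Tensoring with Hadamard matrices of order $2$ gives order $2^tm$ for every $t\geq3\kappa_2^{\log^*m}$.
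Thus $\kappa=3\kappa_2$ works for $m\geq2$, and the case $m=1$ is given by tensor powers of the matrix of order $2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.orders}]
Put $g(n):=w^{t(n)}$, where $t(n):=\kappa_p^{\log^*n}$.
If $h=g(n)m\leq n$, then $\log^*m\leq\log^*n$, and so Theorem~\ref{thm.butson} gives (a).
Then (b) follows from Lemma~\ref{lem.roux} and Theorem~4.2(d) in~\cite{IversonM}.
For the growth of $g$, fix $k$ and put $\lambda=\log^{(k+1)}n$.
For large $n$, we have $\log^*n=k+1+\log^*\lambda$, and $\log^*\lambda=o(\log\lambda)$.
Hence $t(n)=o(\lambda)$, and so $g(n)=2^{o(\lambda)}=o(\log^{(k)}n)$.
\end{proof}

\end{document}
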